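\documentclass{amsart}

\usepackage{amssymb, mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pp}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\Et}{\operatorname{Et}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tr}{\operatorname{Tr}}
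\newcommand{\cores}{\operatorname{cores}}
\newcommand{\sgn}{\operatorname{sgn}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\holim}{holim}

\title{The homotopy type of compact $p$-adic reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $p$-completed classifying space of $G(\bZ_p)$, for a split reductive group~$G$ with Coxeter number less than $p-1$,
is homotopy equivalent to the $p$-completion of the compact Lie group of the same type.
Over an unramified extension of degree~$f$ one obtains $f$ copies of the compact group.
Similarly, the classifying space of the Morava stabilizer group of height $n<p-1$ is $p$-adically equivalent to~$U(n)$.
The equivalences are built from the Galois action on the \'etale homotopy type of~$BG$.
We deduce the unstable continuous $K$-groups of~$\bZ_p$ in rank less than $p-1$, in all degrees, and we give an application to the $K(n)$-local sphere.
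\end{abstract}

\maketitle

\tableofcontents

\section{Introduction.}
Fix a prime~$p$ and an unramified extension $K$ of~$\bQ_p$ of degree~$f$. Write~$\cO$ for its valuation ring, $k$ for its residue field, and $q:=p^f$.
Let $G$ be a split connected reductive $\cO$-group, and let~$G_c$ be the compact connected Lie group with the same root datum.
For a profinite group~$\Gamma$ and a prime~$\ell$, put
\[
B\Gamma^\wedge_\ell := \holim_U B(\Gamma/U)^\wedge_\ell,
\]
where~$U$ runs through the open normal subgroups.
When $\ell \ne p$, the space $BG(\cO)^\wedge_\ell$ coincides with $BG(k)^\wedge_\ell$, and it was determined by Quillen~\cite{Quillen} and Friedlander~\cite{Friedlander}:
it is the space of homotopy fixed points of Frobenius on $(BG_c)^\wedge_\ell$.
When $\ell = p$, the answer for general linear groups in the limit of infinite rank is the calculation of the $p$-adic $K$-theory of~$\cO$ by B\"okstedt and Madsen~\cite{BM}.

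In fixed rank, what has been known at~$p$ is cohomological.
By Lazard~\cite{Lazard}, the $\bQ_p$-cohomology of $G(\cO)$ is abstractly isomorphic to that of the manifold~$G_c^f$.
Dotto and Le Hung~\cite{DLH} have proved the same with mod~$p$ coefficients, when $p$ is not too small.
For the Morava stabilizer group of height~$n$, the work of Kang and Salch~\cite{KS} and of Dotto and Le Hung gives the cohomology of~$U(n)$.
These isomorphisms are obtained by computing both sides, and they leave open the question of whether the spaces themselves are equivalent.

In this paper we show that they are.
Let $d_1, \ldots, d_r$ be the degrees of the fundamental invariants of the Weyl group, where $r$ is the dimension of a maximal torus, and let $h := \max d_i$.
Unless $G$ is a torus, $h$ is the largest Coxeter number of a simple factor of~$G$.

\begin{thm}\label{main split}
Assume that $p > h+1$, and let $\Gamma$ be either $G(\cO)$ or an Iwahori subgroup. Then there are homotopy equivalences
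\[
B\Gamma^\wedge_p \simeq (G_c^f)^\wedge_p \simeq \prod_{i=1}^r \left( (S^{2d_i-1})^\wedge_p \right)^f.
\]
\end{thm}

\begin{thm}\label{main division}
Let $D$ be the central division algebra over~$K$ of invariant~$1/n$, and assume that $p > n+1$.
Then $(B\cO_D^\times)^\wedge_p \simeq (U(n)^f)^\wedge_p$.
Under the same assumption, the extended Morava stabilizer group~$\bG_n$ of height~$n$ satisfies
\[
(B\bG_n)^\wedge_p \simeq U(n)^\wedge_p.
\]
\end{thm}

The second equivalence in Theorem~\ref{main split} is classical~\cite{SerreClasses, Kumpel}, and our contribution is the first.
It computes the unstable analogues of Wagoner's continuous $K$-groups~\cite{Wagoner}.

\begin{corollary}\label{K-groups}
If $G$ is semisimple and simply connected, and $p > h+1$, then for all $i \geq 2$ we have
\[
\varprojlim_m \left( \pi_i(BG(\cO/p^m)^+) \otimes \bZ_p \right) \cong \pi_i(G_c)^{\oplus f} \otimes \bZ_p.
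\]
\end{corollary}

Theorem~\ref{main division} has the following consequence.
Write $E$ for the Morava $E$-theory of the Honda formal group of height~$n$ over~$\bF_{p^n}$, and $\bS_p$ for the $p$-complete sphere spectrum.

\begin{corollary}\label{chromatic}
If $p > n+1$, then there is a map of $E_\infty$-rings $\bS_p^{U(n)} \to L_{K(n)}\bS$, and the image of $H^*(\bG_n, \bZ_p) \to H^*(\bG_n, E_0)$ consists of permanent cycles
in the descent spectral sequence. They detect an exterior subalgebra
\[
\wedge_{\bZ_p}(\zeta_1, \ldots, \zeta_n) \subset \pi_*L_{K(n)}\bS, \qquad \deg \zeta_i = 1-2i.
\]
\end{corollary}

\begin{rk}
\begin{enumerate}
\item The bounds on~$p$ cannot be lowered in general.
The groups $\GL_{p-1}(\bZ_p)$ and $\bG_{p-1}$ contain elements of order~$p$, so their mod~$p$ cohomology is infinite-dimensional.
\item If $f \dim G \leq 2p$, then Theorem~\ref{main split} can be deduced from~\cite{DLH} by obstruction theory.
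Beyond this range, an exterior cohomology algebra does not determine a homotopy type.
For instance, if $a, b$ are odd and $a+b = 2p-2$, then $\alpha_1 \in \pi_{2p}(S^3)$ defines an $S^3$-fibration over $S^a \times S^b$
whose cohomology is exterior on $x_3, x_a, x_b$, and in which $P^1x_3$ is a nonzero multiple of $x_3x_ax_b$.
\item The survival of the classes in Corollary~\ref{chromatic} is one of the assertions of Hopkins' chromatic splitting conjecture~\cite[Conjecture~4.2]{Hovey}.
It holds for degree reasons when $n^2 \leq 2p-2$, and rationally it is a theorem of Barthel, Schlank, Stapleton and Weinstein~\cite{BSSW}.
We prove nothing about the other assertions of the conjecture; see~\cite{BMRSSWZ, OpenAI} for recent work on them, the latter also in the range $p > n+1$.
\end{enumerate}
\end{rk}

Both theorems follow from Theorem~\ref{holonomy theorem}, whose proof we now outline for $\Gamma = G(\bZ_p)$.
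The $p$-complete \'etale homotopy type~$Y$ of $BG_{\overline \bQ_p}$ is $(BG_c)^\wedge_p$, and it has an action of the absolute Galois group of~$\bQ_p$.
Since the elements of~$\Gamma$ are rational points of~$G$, there is a Galois-invariant map $\varphi: B\Gamma \to Y$, which we construct in Section~\ref{Chern classes}.
If~$\tau$ acts on~$\mu_p$ by a generator of~$\bF_p^\times$, then $Y^{h\tau}$ is contractible, and so $\tau$ determines a null-homotopy of~$\varphi$.
Any other Galois element~$x$ moves this to a second null-homotopy, and the difference of the two is a map
\[
B\Gamma \to \Omega Y \simeq (G_c)^\wedge_p.
\]
We prove in Section~\ref{homotopy type} that this is an equivalence for a suitable~$x$.

The main point is that the K\"unneth components of the \'etale Chern classes, which lie in $H^{2d-1}(\Gamma, \bZ_p) \otimes H^1(\bQ_p, \bZ_p(d))$, generate the integral cohomology of~$\Gamma$.
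This is Theorem~\ref{integral cohomology}. Rather than study these classes one at a time, we show that their product is a fundamental class, which is a statement about volumes.
By theorems of Huber--Kings and Bloch--Kato, the class of degree $2d-1$ corresponds in Lie algebra cohomology to $p^{-d}$ times a standard primitive form.
On the other hand, the Lazard lattice of a pro-$p$ Iwahori subgroup has index $p^{\sum d_i}$ in the Chevalley lattice. These powers of~$p$ cancel.
The dimension of $H^*(\Gamma, \bF_p)$, which we take from~\cite{DLH}, then shows that there are no further classes.

\begin{rk}
Comparing $B\GL_n(R)$ with a space defined by \'etale homotopy theory is an idea of Dwyer and Friedlander~\cite{DF}.
For $R = \bZ[1/2]$ and large~$n$, their comparison map is not an isomorphism on mod~$2$ cohomology~\cite{DwyerExotic}.
Our use of henselian rings of germs goes back to Suslin~\cite{Suslin}.
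The idea of relating volumes of reductive groups to regulators, through the top cohomology, is due to Huber and Kings~\cite{HKTamagawa}.
\end{rk}

\section{Background.}\label{background}
All cohomology of profinite groups is continuous, and $v$ denotes the valuation with $v(p) = 1$.
We fix an algebraic closure~$\overline K$ and a field isomorphism $\overline K \cong \bC$, and we put $\cG := \Gal(\overline K/K)$.

\subsection{The groups.}\label{groups}
We treat two cases in parallel. In each of them we have a reductive $K$-group~$G$ with Lie algebra~$\fg$, an $\cO$-lattice $\fl \subset \fg$,
a compact open subgroup $\Gamma \subset G(K)$, and a pro-$p$ Sylow subgroup $P \subset \Gamma$.
\begin{enumerate}
\item[(A)] $G$ is the base change of a split connected reductive group over~$\bZ$, $\fl$ is its Lie algebra over~$\cO$, $\Gamma = G(\cO)$, and $P$ is a pro-$p$ Iwahori subgroup.
\item[(B)] $G$ is the group of units of~$D$, $\fl = \cO_D$, $\Gamma = \cO_D^\times$, and $P = 1+\mathfrak{m}_D$. Here $G_c = U(n)$, $r = h = n$, and $d_i = i$.
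\end{enumerate}
We assume throughout that $p > h+1$, so that $1 \leq d_i \leq p-2$.
The group~$P$ is then torsion-free: in case~(A) it is $p$-valued by~\cite[Proposition~3.4]{LS}, and in case~(B) the field $K(\mu_p)$ is too large to embed in~$D$.

Let~$\nu$ be the number of positive roots of~$G_{\overline K}$. Then
\begin{equation}\label{numerology}
\sum\nolimits_i d_i = \nu + r, \qquad \dim G = 2\nu + r = \sum\nolimits_i (2d_i-1).
\end{equation}
We write $t := f \dim G$. For $m \geq 1$, the congruence subgroup $\Gamma_m := \exp(p^m\fl)$ is uniform, $[\Gamma_1 : \Gamma_m] = p^{(m-1)t}$, and
\begin{equation}\label{index}
[P : \Gamma_1] = q^{\nu} \text{ in case (A)}, \qquad [P: \Gamma_1] = q^{n(n-1)} = q^{2\nu} \text{ in case (B)}.
\end{equation}
We will need the following part of the results of Dotto and Le Hung.

\begin{thm}[{\cite[Theorem~1.1 and Section~5.2]{DLH}}]\label{dimension}
In both cases, $H^*(\Gamma, \bF_p)$ has dimension~$2^{fr}$. In case~(A), restriction to an Iwahori subgroup is an isomorphism on $\bF_p$-cohomology.
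\end{thm}

\subsection{Characteristic classes.}\label{characteristic classes}
The order of the Weyl group~$W$ is $\prod d_i$, which is prime to~$p$.
By Borel's theorems~\cite{Borel}, if $X^*$ is the character lattice of a maximal torus, then
\[
H^*(BG_c, \bZ_{(p)}) = \Sym(X^* \otimes \bZ_{(p)})^W
\]
is a polynomial ring on generators of degrees~$2d_i$, and $H^*(G_c, \bZ_{(p)})$ is the exterior algebra on their suspensions.

\begin{lemma}\label{generators}
There are virtual representations $V_1, \ldots, V_r$ of~$G$ over~$K$, defined over~$\bQ$ in case~(A), such that the Chern classes $c_{d_i}(V_i)$ generate $H^*(BG_c, \bZ_{(p)})$.
\end{lemma}
\begin{proof}
Let $s_d(V)$ be the sum of the $d$-th powers of the weights of~$V$. It is additive in~$V$, and congruent to $\pm d\,c_d(V)$ modulo decomposables.
Since $d_i < p$, it suffices to find generators of the form $s_{d_i}(V_i)$.
In case~(B) we take $V_i := D$, which becomes $n$ copies of the standard representation over~$\overline K$.
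In case~(A), the invariants of degree $d<p$ are spanned over~$\bZ_{(p)}$ by the sums $\sum_{w \in W}(w\lambda)^d$, and $\sum_{w \in W}e^{w\lambda}$ is the character of a virtual representation.
So every invariant of degree~$d$ is a unit multiple of some~$s_d(V)$.
\end{proof}

We fix the $V_i$ as in this proof. For a representation $\rho: G \to \GL(V)$, define
\[
\beta_d(V)(X_1, \ldots, X_{2d-1}) := \frac{((d-1)!)^2}{(2d-1)!}\sum_{\sigma \in S_{2d-1}} \sgn(\sigma) \Tr\left(\rho(X_{\sigma(1)}) \cdots \rho(X_{\sigma(2d-1)})\right).
\]
This is an invariant alternating form on~$\fg$. It is additive in~$V$, and so it makes sense for virtual representations.
It is the transgression of the $d$-th Chern polynomial: over~$\bC$, the invariant differential form $(2\pi i)^{-d}\beta_d(V)$ on~$G_c$ represents the suspension of~$c_d(V)$, up to sign~\cite[Section~3]{CS}.
Our convention for wedge products is that $x_1 \wedge \cdots \wedge x_s$ is the form $\det(x_i(X_j))$.

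\subsection{The Lazard isomorphism.}\label{Lazard isomorphism}
Let $H$ be a compact open subgroup of the $K$-points of a connected reductive group with Lie algebra~$\fg$, and regard~$\fg$ as a Lie algebra over~$\bQ_p$.
Then $H^*(H, \bQ_p)$ can be computed with locally analytic cochains, and there is an isomorphism of algebras
\begin{equation}\label{Lazard}
H^*(H, \bQ_p) \cong H^*(\fg, \bQ_p),
\end{equation}
by~\cite[V.2.3.10, V.2.4.10]{Lazard} and the triviality of the adjoint action on the right-hand side~\cite{CW}.
By~\cite[Proposition~4.2.4]{HK}, it sends an analytic cocycle~$c$ to the form
\begin{equation}\label{differentiation}
(X_1, \ldots, X_s) \mapsto \sum_{\sigma \in S_s}\sgn(\sigma)\,\partial_{a_1}\cdots\partial_{a_s}\,c(\exp a_1X_{\sigma(1)}, \ldots, \exp a_sX_{\sigma(s)})\big|_{a = 0}.
\end{equation}
We use~\eqref{Lazard} to regard $\beta_d(V)$ as an element of $H^{2d-1}(H, \bQ_p) \otimes_{\bQ_p} K$.
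For $H = \GL_N(\cO)$ and the standard representation we just write~$\beta_d$.
The algebra $H^*(\GL_N(\cO), \bQ_p)$ is exterior on the classes $\lambda \circ \beta_d$, where $1 \leq d \leq N$ and $\lambda$ runs through a basis of $\Hom_{\bQ_p}(K, \bQ_p)$.

\subsection{Galois cohomology and regulators.}\label{Galois cohomology}
Since $K$ is unramified, the mod~$p$ cyclotomic character $\omega: \cG \to \bF_p^\times$ is surjective. By local duality,
\begin{equation}\label{vanishing}
H^0(K, \bF_p(d)) = 0 \text{ for } 1 \leq d \leq p-2, \qquad H^{\geq 2}(K, \bF_p(d)) = 0 \text{ for } 2 \leq d \leq p-2.
\end{equation}
Put $M_d := H^1(K, \bZ_p(d))$ for $2 \leq d \leq p-2$, and let $M_1 \subset H^1(K, \bZ_p(1))$ be the image of $1+p\cO$ under the Kummer map.
In all cases $M_d/p$ embeds in $H^1(K, \bF_p(d))$, with equality if $d \geq 2$.
Let $\exp_d: K \to H^1(K, \bQ_p(d))$ be the Bloch--Kato exponential.

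\begin{thm}[{Bloch--Kato, \cite[Theorem~4.1, Lemma~4.5]{BK}}]\label{Bloch-Kato}
For $1 \leq d \leq p-2$, the map $\exp_d$ restricts to an isomorphism $p^d\cO \to M_d$.
\end{thm}

In the notation of \emph{loc.\ cit.}, the strongly divisible lattice attached to $\bZ_p(d)$ is~$\cO$, with Frobenius $p^{-d}\sigma$, and the preimage of~$M_d$ is $(1-p^{-d}\sigma)^{-1}\cO = p^d\cO$.
In particular $M_d$ is free of rank~$f$ over~$\bZ_p$.

For $d \geq 2$, let $r_d: K_{2d-1}(\cO) \to H^1(K, \bQ_p(d))$ be Soul\'e's \'etale Chern class map.
Let $b_d : K_{2d-1}(\cO) \to K$ be the composition of the Hurewicz map with evaluation of~$\beta_d$ on the homology of the discrete group $\GL_N(\cO)$, for $N$ large.

\begin{thm}[{Huber--Kings, \cite[Theorem~1.3.2]{HK}}]\label{Huber-Kings}
We have $r_d = \pm \exp_d \circ\, b_d$.
\end{thm}

The sign depends on conventions, and plays no role. The same is true of the factor $(d-1)!$ that appears if one uses the Chern character, because we only need $d < p$.

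\subsection{$p$-profinite spaces.}\label{profinite spaces}
A space is $p$-finite if it has finitely many components, and finitely many nonzero homotopy groups, all of which are finite $p$-groups.
A $p$-profinite space is a pro-object in the $\infty$-category of $p$-finite spaces. We refer to~\cite{Morel} and~\cite[Section~3]{Lurie} for the following facts.
\begin{enumerate}
\item A map of $p$-profinite spaces is an equivalence if it induces an isomorphism on $\bF_p$-cohomology.
\item Every space or pro-space~$Z$ has a $p$-profinite completion~$\widehat Z$, with the same $\bF_p$-cohomology.
If $Z$ is a space whose $\bF_p$-cohomology is finite in each degree, then the homotopy limit of~$\widehat Z$ is~$Z^\wedge_p$.
\item The cochain functor $C^*(-, \bF_p)$ takes fibre products to relative tensor products. This follows from the Eilenberg--Moore theorem for $p$-finite spaces~\cite{DwyerEM}.
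\item A simplicial affine scheme~$Z_\bullet$ has a functorial $p$-profinite \'etale homotopy type $\Et(Z_\bullet)$, whose cochains compute $H^*_{\text{\'et}}(Z_\bullet, \bF_p)$.
\end{enumerate}
We write $\widehat{B\Gamma}$ for the completion of the pro-space $\{B(\Gamma/U)\}_U$. Its cohomology is $H^*(\Gamma, \bF_p)$, and its homotopy limit is $B\Gamma^\wedge_p$.
Let $B_\bullet G$ be the bar construction of~$G$ over~$K$. Artin's comparison theorem gives
\[
Y := \Et(B_\bullet G_{\overline K}) \simeq \widehat{BG_c},
\]
see~\cite[Chapter~8]{Friedlander}. Hence $\Omega Y \simeq \widehat{G_c}$, by~(1) and~(3).
The abstract group~$\cG$ acts on~$Y$ by functoriality. We will not need any continuity property of this action.

\section{\'Etale Chern classes.}\label{Chern classes}
In this section we attach integral cohomology classes to representations of~$G$, and we compute their images under~\eqref{Lazard}.
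For this section only, $G$ can be any connected reductive $K$-group, and $\Gamma$ any compact open subgroup of~$G(K)$.

\subsection{Construction.}
For a profinite set~$S$, let $C(S, K)$ be the ring of continuous functions $S \to K$, and let $C^\infty(S, K)$ be the subring of locally constant functions.

\begin{lemma}\label{rigidity}
The map $\pi: \Spec C(S, K) \to \Spec C^\infty(S, K)$ induces an isomorphism on \'etale cohomology with coefficients in any finite $\cG$-module~$M$.
The same holds after base change to~$\overline K$.
\end{lemma}
\begin{proof}
The target has underlying space~$S$, and all its local rings are~$K$.
The geometric stalk of $R\pi_*M$ at $s \in S$ is therefore the cohomology of $A_s \otimes_K \overline K$, where $A_s$ is the ring of germs at~$s$ of continuous functions.
The ring $A_s$ is local with residue field~$K$. It is henselian, because a simple root of a polynomial over~$K$ varies continuously with the coefficients.
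So $A_s \otimes_K \overline K$ is strictly henselian, and $M \to R\pi_*M$ is an isomorphism. The same computation of stalks applies over~$\overline K$.
\end{proof}

The inclusion $\Gamma^m \subset G(K)^m$ is a $C(\Gamma^m, K)$-point of~$G^m$. We thus have maps of simplicial $K$-schemes
\begin{equation}\label{zigzag}
\Spec C^\infty(\Gamma^\bullet, K) \longleftarrow \Spec C(\Gamma^\bullet, K) \longrightarrow B_\bullet G.
\end{equation}
The \'etale cohomology of the left-hand term with coefficients in~$M$ is $H^*(\Gamma \times \cG, M)$.
After base change to~$\overline K$, its \'etale homotopy type is the realization of the simplicial profinite set~$\Gamma^\bullet$, that is $\widehat{B\Gamma}$, with the trivial action of~$\cG$.
By Lemma~\ref{rigidity} we can invert the left-hand arrow, and we obtain a $\cG$-equivariant map
\begin{equation}\label{phi}
\varphi: \widehat{B\Gamma} \to Y,
\end{equation}
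together with pullback maps $H^*_{\text{\'et}}(B_\bullet G, M) \to H^*(\Gamma \times \cG, M)$.

A virtual representation~$V$ of~$G$ has Chern classes in $H^{2d}_{\text{\'et}}(B_\bullet G, \bZ/p^m(d))$.
We pull them back and take the limit over~$m$, noting that all the groups $H^i(\Gamma \times \cG, \bZ/p^m(d))$ are finite. This defines
\[
e_d(V) \in H^{2d}(\Gamma \times \cG, \bZ_p(d)).
\]

\begin{lemma}\label{additivity}
If $1 \leq d \leq p-2$, then $e_d(V)$ lies in the summand $H^{2d-1}(\Gamma, \bZ_p) \otimes M_d$, and it is additive in~$V$.
\end{lemma}
\begin{proof}
The first Chern class is the Kummer boundary of the determinant line bundle, which is given by the cocycle $\det_V \in C(\Gamma, K)^\times$.
So $e_1(V)$ is, up to sign, the composition of $\det_V : \Gamma \to \cO^\times$ with the Kummer map. This proves the case $d = 1$.

Let $d \geq 2$. By~\eqref{vanishing}, the cohomology of~$\cG$ with coefficients in $\bZ/p^m(d)$ is $M_d/p^m$, placed in degree one.
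Hence $H^{2d}(\Gamma \times \cG, \bZ_p(d))$ is equal to $H^{2d-1}(\Gamma, \bZ_p) \otimes M_d$.
By the Whitney formula, additivity follows if $e_a(V)e_b(V') = 0$ whenever $a, b \geq 1$ and $a+b = d$.
Consider the multiplicative spectral sequences
\[
H^i(\cG, H^j(\Gamma, \bZ/p^m)(*)) \Rightarrow H^{i+j}(\Gamma \times \cG, \bZ/p^m(*)).
\]
By~\eqref{vanishing}, the column $i = 0$ is zero for the twists $a$ and~$b$, so the product has filtration at least two.
Again by~\eqref{vanishing}, the columns $i \geq 2$ are zero for the twist~$d$.
\end{proof}

\subsection{Comparison with Lie algebra cohomology.}
Theorem~\ref{Huber-Kings} concerns the $K$-theory of~$\cO$ as a discrete ring. To deduce from it an identity in continuous cohomology, we need enough elements of $K_{2d-1}(\cO)$.
They are supplied by Soul\'e's cyclotomic elements, which we detect with Kummer's logarithmic derivatives.

\begin{lemma}\label{enough elements}
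If $2 \leq d \leq p-2$, then the image of~$r_d$ spans $H^1(K, \bQ_p(d))$ over~$\bQ_p$.
\end{lemma}
\begin{proof}
Let $F := \bQ(\mu_{q-1}) \subset K$. By Soul\'e's theorem~\cite{Soule79, Soule81}, the Chern class map
\[
K_{2d-1}(\cO_F) \otimes \bQ_p \to H^1(\cO_F[1/p], \bQ_p(d))
\]
is surjective. By Nakayama's lemma, it is therefore enough to show that $H^1(\cO_F[1/p], \bZ_p(d))$ surjects onto $M_d/p = H^1(K, \bF_p(d))$.

Choose a compatible system $(\xi_m)$ of primitive $p^m$-th roots of unity, and let $z \in \mu_{q-1} \setminus \{1\}$.
The units $u_m := 1 - z^{p^{1-m}}\xi_m$ of $F(\mu_{p^m})$ are compatible under norms.
As in~\cite{Soule81}, the corestrictions of $u_m \otimes \xi_m^{\otimes(d-1)}$ define an element of $H^1(\cO_F[1/p], \bZ_p(d))$. Its image in $H^1(K, \bF_p(d))$ is
\[
\cores_{L/K}\left((1-z\xi_1) \otimes \xi_1^{\otimes(d-1)}\right), \qquad L := K(\mu_p).
\]
Put $j := p-d$, so that $2 \leq j \leq p-2$.
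Restriction to~$L$ identifies $H^1(K, \bF_p(d))$ with the $\omega^{j}$-eigenspace of $L^\times \otimes \bF_p$, which is also that of $\cO_L^\times \otimes \bF_p$.
The displayed class goes to a nonzero multiple of the projection of $1-z\xi_1$. We must show that these projections span the eigenspace, which has dimension~$f$.

Write $\cO_L/p = k[T]/T^{p-1}$, where $\xi_1 = \exp T$, so that $\Gal(L/K)$ acts on~$T$ through~$\omega$.
For $u \in \cO_L^\times$, let $\ell_j(u) \in k$ be the coefficient of~$T^j$ in $\log(u/u(0))$.
Then $\ell_j$ is a homomorphism, and it factors through the projection to the $\omega^j$-eigenspace.
So it suffices to prove that the elements $\ell_j(1-z\xi_1)$ span~$k$ over~$\bF_p$.

If $w := (1-z\exp T)^{-1}$, then the derivative of $\log(1-z\exp T)$ is $1-w$, and the derivative of~$w$ is $w^2-w$. Hence
\[
j!\,\ell_j(1-z\xi_1) = R_j\left(\frac{1}{1-z}\right), \quad \text{ where } R_1 := 1-w, \quad R_{i+1} := (w^2-w)R_i'.
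\]
The polynomial $R_j \in \bF_p[w]$ has degree exactly~$j$, and it vanishes at~$0$ and~$1$. As $z$ varies, $1/(1-z)$ takes all values in $k \setminus \{0, 1\}$.
If our elements did not span, there would be $a \in k^\times$ such that $\Tr_{k/\bF_p}(aR_j(w)) = 0$ for all $w \in k$.
Then $\sum_{i=0}^{f-1}(aR_j)^{p^i}$ would have $q$ roots, although its degree is $jp^{f-1} < q$.
\end{proof}

\begin{pp}\label{comparison}
If $1 \leq d \leq p-2$, then
\[
e_d(V) = \pm \exp_d \circ\, \beta_d(V) \quad \text{ in } H^{2d-1}(\Gamma, \bQ_p) \otimes_{\bZ_p} M_d,
\]
with a sign that does not depend on~$V$.
\end{pp}
\begin{proof}
For $d = 1$, this follows from the description of $e_1(V)$ given above, because $\beta_1(V)$ is the homomorphism $\log \circ \det_V$.

Let $d \geq 2$. Both sides are additive in~$V$ and functorial in $(G, \Gamma)$, and $\Gamma$ preserves a lattice in every representation.
So we can assume that $\Gamma = \GL_N(\cO)$, that $V$ is the standard representation, and that $N$ is as large as we wish.
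In the limit over~$N$, the rational cohomology is a Hopf algebra under block sum, and it is exterior on the primitive classes $\lambda \circ \beta_i$.
These classes therefore span its primitive subspace. By Lemma~\ref{additivity}, $e_d(V)$ is compatible with increasing~$N$, and primitive. Hence
\[
e_d(V) = \Theta \circ \beta_d
\]
for some $\bQ_p$-linear map $\Theta : K \to H^1(K, \bQ_p(d))$.

The map~$r_d$ is defined by pulling back~$c_d$ along $\coprod_{\Gamma^\bullet}\Spec K \to B_\bullet \GL_N$, and evaluating on the image of the Hurewicz map.
This morphism factors through $\Spec C(\Gamma^\bullet, K)$, so the class which defines~$r_d$ is the restriction of $e_d(V)$ to the discrete group~$\Gamma$.
It follows that $r_d = \Theta \circ b_d$.
By Theorem~\ref{Huber-Kings}, $\Theta$ agrees with $\pm \exp_d$ on the image of~$b_d$.
Since $K$ and $H^1(K, \bQ_p(d))$ both have dimension~$f$, Lemma~\ref{enough elements} shows that this image spans~$K$. Hence $\Theta = \pm\exp_d$.
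\end{proof}

\section{Integral cohomology.}\label{volumes}
We return to the groups of Section~\ref{groups}. Choose a basis $\lambda_1, \ldots, \lambda_f$ of $\Hom_{\bZ_p}(\cO, \bZ_p)$.
By Theorem~\ref{Bloch-Kato}, the functionals $p^{-d}\lambda_j \circ \exp_d^{-1}$ form a basis of the dual of~$M_d$.
Applying them to $e_{d_i}(V_i)$ we obtain classes
\[
e_{ij} \in H^{2d_i-1}(\Gamma, \bZ_p), \qquad 1 \leq i \leq r, \quad 1 \leq j \leq f.
\]
By Proposition~\ref{comparison}, the image of $e_{ij}$ in $H^*(\fg, \bQ_p)$ is
\begin{equation}\label{image of e}
\pm p^{-d_i}\, \lambda_j \circ \beta_{d_i}(V_i).
\end{equation}
This section is devoted to the following theorem, which also describes the integral cohomology as an explicit lattice in Lie algebra cohomology.

\begin{thm}\label{integral cohomology}
The algebras $H^*(\Gamma, \bZ_p)$ and $H^*(\Gamma, \bF_p)$ are exterior on the classes~$e_{ij}$.
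\end{thm}
\begin{proof}
By Proposition~\ref{top class} below, the product of all the $e_{ij}$ is nonzero modulo~$p$.
Every nonzero ideal of a finite-dimensional exterior algebra contains the product of the generators, so the map $\wedge_{\bF_p}(e_{ij}) \to H^*(\Gamma, \bF_p)$ is injective.
It is bijective by Theorem~\ref{dimension}.
In particular $H^*(\Gamma, \bZ_p) \to H^*(\Gamma, \bF_p)$ is surjective. So the finitely generated $\bZ_p$-module $H^*(\Gamma, \bZ_p)$ is torsion-free, and the integral statement follows from Nakayama's lemma.
\end{proof}

We now carry out the volume computation. If $\alpha$ is a form of top degree and $\Lambda$ is a lattice, we write $v(\alpha, \Lambda)$ for the valuation of~$\alpha$ on a basis of~$\Lambda$.
We use this notation both for $K$-linear forms and $\cO$-bases, and for $\bQ_p$-linear forms and $\bZ_p$-bases.
By~\eqref{numerology}, the $K$-linear form
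\[
\Omega := \beta_{d_1}(V_1) \wedge \cdots \wedge \beta_{d_r}(V_r)
\]
on~$\fg$ has top degree.

\begin{lemma}\label{archimedean volume}
We have $v(\Omega, \fl) = 0$ in case~(A), and $v(\Omega, \fl) = \nu$ in case~(B).
\end{lemma}
\begin{proof}
In case~(A) we have $\Omega = a\Omega_0$, where $a \in \bQ$ and $\Omega_0$ is the volume form of a Chevalley basis.
We compute~$v(a)$ by integrating over~$G_c$.
By Section~\ref{characteristic classes}, the form $(2\pi i)^{-\sum d_i}\Omega$ represents a generator of the top cohomology of~$G_c$ with $\bZ_{(p)}$-coefficients. Hence
\[
\left|\int_{G_c}\Omega\right| \in \pi^{\sum d_i}\,\bZ_{(p)}^\times.
\]
Macdonald's formula~\cite{Macdonald} says that $G_c$ has volume $\prod_i 2\pi^{d_i}/(d_i-1)!$, for the measure that gives covolume one to the Chevalley lattice of the compact form.
This measure differs from~$|\Omega_0|$ by a power of~$2$. Since $p$ is odd and $d_i < p$, we conclude that $v(a) = 0$.

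In case~(B), let $\cO'$ be the unramified extension of~$\cO$ of degree~$n$.
Then $\cO_D \otimes_{\cO} \cO'$ is the order of matrices in $M_n(\cO')$ that are upper triangular modulo~$p$, which has colength~$\nu$.
The claim now follows from case~(A) for~$\GL_n$, with each $V_i$ equal to $n$ copies of the standard representation.
\end{proof}

Since $\fg$ is unimodular, $H^t(\fg, \bQ_p)$ is the line of $\bQ_p$-linear forms of top degree.
So $v(u, \Lambda)$ makes sense for a class~$u$ of degree~$t$ on any open subgroup of~$\Gamma$.
The next lemma is close to the integral Lazard isomorphism of~\cite{HKN}; we give a direct argument in order to keep track of the normalization~\eqref{differentiation}.

\begin{lemma}\label{p-adic volume}
The module $H^t(P, \bZ_p)$ is free of rank one, and a generator~$u$ satisfies $v(u, p\fl) = v([P:\Gamma_1])$.
\end{lemma}
\begin{proof}
The groups $P$ and~$\Gamma_m$ are torsion-free, and their adjoint representations have trivial determinant.
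By~\cite[V.2.5.8]{Lazard} and~\cite{SerreDimension}, they are orientable Poincar\'e duality groups of dimension~$t$.
Hence their $t$-th cohomology groups with $\bZ_p$-coefficients are free of rank one, and corestriction is an isomorphism between them.
It follows that $u$ restricts to $[P:\Gamma_m]$ times a generator~$u_m$ of $H^t(\Gamma_m, \bZ_p)$.
Since $[\Gamma_1:\Gamma_m] = [p\fl:p^m\fl]$, it suffices to prove that $v(u_m, p^m\fl) = 0$ for one value of~$m$.

Let $x_1, \ldots, x_t$ be the coordinates given by a $\bZ_p$-basis of~$\fl$. We regard them as functions on~$\Gamma_1$ via the logarithm.
Let $c$ be a locally analytic cocycle on~$\Gamma_1$ that corresponds to $x_1 \wedge \cdots \wedge x_t$, and expand it as a power series at the identity.
Its lowest homogeneous term is a polynomial cocycle for the additive group~$\fg$.
In characteristic zero, the $t$-th cohomology of the complex of polynomial cochains is spanned by $x_1(g_1)\cdots x_t(g_t)$.
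After subtracting from~$c$ the coboundaries of finitely many polynomial cochains on~$\Gamma_1$, we can therefore assume that
\[
c(g_1, \ldots, g_t) = a\,x_1(g_1)\cdots x_t(g_t) + (\text{terms of degree} > t).
\]
By~\eqref{differentiation} we have $a = 1$.
For large~$m$, the cocycle $p^{-mt}c$ is then $\bZ_p$-valued on~$\Gamma_m$, and it reduces modulo~$p$ to the cup product of the homomorphisms $p^{-m}x_i : \Gamma_m \to \bF_p$.
These form a basis of $H^1(\Gamma_m, \bF_p)$, and $H^*(\Gamma_m, \bF_p)$ is the exterior algebra on~$H^1$ by~\cite[V.2.5.7.1]{Lazard}.
So $p^{-mt}c$ generates $H^t(\Gamma_m, \bZ_p)$, and it takes the value~$1$ on a basis of~$p^m\fl$.
\end{proof}

\begin{pp}\label{top class}
The product $e := \prod_{i,j}e_{ij}$ restricts to a generator of $H^t(P, \bZ_p)$. In particular, its image in $H^t(\Gamma, \bF_p)$ is not zero.
\end{pp}
\begin{proof}
Since $K$ is unramified, we can write $\lambda_j = \sum_\sigma a_{j\sigma}\sigma$, where $\sigma$ runs through $\Gal(K/\bQ_p)$ and $(a_{j\sigma}) \in \GL_f(\cO)$.
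The forms $\sigma \circ \beta_{d_i}(V_i)$ have odd degree, so they anticommute. By~\eqref{image of e}, the form attached to~$e$ is therefore
\[
\pm q^{-\sum d_i}\det(a_{j\sigma})^r\bigwedge\nolimits_\sigma (\sigma \circ \Omega).
\]
We can evaluate it on the lattice $\fl \otimes_{\bZ_p} \cO = \prod_\sigma \fl \otimes_{\cO, \sigma} \cO$, where $\sigma \circ \Omega$ is a form of top degree on the factor indexed by~$\sigma$.
Using~\eqref{numerology}, we find that
\[
v(e, p\fl) = f\left(\dim G - \sum\nolimits_i d_i + v(\Omega, \fl)\right) = f(\nu + v(\Omega, \fl)).
\]
By Lemma~\ref{archimedean volume}, this is $f\nu$ in case~(A) and $2f\nu$ in case~(B). By~\eqref{index}, it equals $v([P:\Gamma_1])$ in both cases.
We conclude by Lemma~\ref{p-adic volume}, together with the injectivity of $H^t(P, \bZ_p)/p \to H^t(P, \bF_p)$.
\end{proof}

\section{Homotopy types.}\label{homotopy type}

\subsection{Galois fixed points.}
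Choose $\tau \in \cG$ such that $\omega(\tau)$ generates~$\bF_p^\times$.

\begin{lemma}\label{choice of elements}
There are $x_1, \ldots, x_f \in \ker \omega$ with the following property. If $\Pi$ is the free group on $\tau, x_1, \ldots, x_f$, then pullback along $\Pi \to \cG$ gives an injection
\[
M_d/p \to H^1(\Pi, \bF_p(d))
\]
for all $1 \leq d \leq p-2$.
\end{lemma}
\begin{proof}
Since $\ker \omega$ has index prime to~$p$, restriction embeds $M_d/p$ in the group of $\cG$-equivariant homomorphisms $\ker \omega \to \bF_p(d)$.
Evaluation thus defines an equivariant homomorphism
\[
\ker \omega \to \bigoplus_{d=1}^{p-2}\Hom(M_d/p, \bF_p(d)),
\]
which surjects onto each summand. The summands are isotypic for distinct characters of~$\cG$, so the homomorphism is surjective.
Each summand has dimension~$f$, and we choose $x_1, \ldots, x_f$ whose images form a basis in every one of them.
A coboundary on~$\Pi$ vanishes on the~$x_j$, because they act trivially on~$\bF_p(d)$. A class in $M_d/p$ that vanishes on all the~$x_j$ is zero by construction.
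\end{proof}

\begin{lemma}\label{fixed points}
The $p$-profinite space $Y^{h\Pi}$ is equivalent to $\widehat{G_c^f}$.
\end{lemma}
\begin{proof}
For $\gamma \in \cG$, let $Y^{h\gamma}$ be the fibre product of the diagonal and the graph of~$\gamma$ in $Y \times Y$. Since $B\Pi$ is a wedge of circles,
\[
Y^{h\Pi} = Y^{h\tau} \times_Y Y^{hx_1} \times_Y \cdots \times_Y Y^{hx_f}.
\]
By Lemma~\ref{generators}, $H^*(Y, \bF_p)$ is a polynomial ring on the classes $y_i := c_{d_i}(V_i)$, once we choose a generator of~$\mu_p$.
The $V_i$ are defined over~$K$, so $y_i$ is $\cG$-invariant as a class with coefficients in $\bF_p(d_i)$.
Hence $\tau$ multiplies $y_i$ by $\omega(\tau)^{-d_i}$, which is not~$1$ because $1 \leq d_i \leq p-2$.
The $E_2$-page of the Eilenberg--Moore spectral sequence for $Y^{h\tau}$ is the Koszul homology of the sequence $(1-\omega(\tau)^{-d_i})y_i$ in $\bF_p[y_1, \ldots, y_r]$.
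This is~$\bF_p$ in degree zero, and so $Y^{h\tau}$ is contractible.

Let $y$ be the resulting point of~$Y$. Then $Y^{h\Pi}$ is the product of the spaces of paths from $y$ to~$x_jy$. Since $Y$ is connected, each of them is equivalent to $\Omega Y \simeq \widehat{G_c}$.
\end{proof}

The map~\eqref{phi} is equivariant for the trivial action on its source, so it induces a map $\varphi_\Pi: \widehat{B\Gamma} \to Y^{h\Pi}$.

\begin{thm}\label{holonomy theorem}
In both cases~(A) and~(B), the map $\varphi_\Pi : \widehat{B\Gamma} \to Y^{h\Pi} \simeq \widehat{G_c^f}$ is an equivalence.
\end{thm}
\begin{proof}
The mod~$p$ cohomology of both sides has dimension~$2^{fr}$. By Theorem~\ref{integral cohomology}, it therefore suffices to show that the reduction of every~$e_{ij}$ lies in the image of~$\varphi_\Pi^*$.

Fix~$i$ and put $d := d_i$. For any simplicial affine $K$-scheme~$Z_\bullet$ there is a natural map
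\[
R\Gamma_{\text{\'et}}(Z_\bullet, \bF_p(d)) \to C^*(\Et(Z_{\bullet, \overline K}), \bF_p(d))^{h\Pi}.
\]
For the left-hand term of~\eqref{zigzag}, it is the pullback from $\Gamma \times \cG$ to $\Gamma \times \Pi$.
For $B_\bullet G$, it sends $c_d(V_i)$ to a class of degree~$2d$ in $C^*(Y, \bF_p(d))^{h\Pi}$.
We pull back this class along the tautological map $Y^{h\Pi} \to Y$, which is equivariant for the trivial action on the source.
Since $H^*(\Pi, \bF_p(d))$ is concentrated in degree one, we obtain an element
\[
\varepsilon \in H^{2d-1}(Y^{h\Pi}, \bF_p) \otimes H^1(\Pi, \bF_p(d)).
\]
By naturality with respect to~\eqref{zigzag}, $\varphi_\Pi^*\varepsilon$ is the image of $e_d(V_i)$ under
\[
H^{2d-1}(\Gamma, \bF_p) \otimes M_d/p \to H^{2d-1}(\Gamma, \bF_p) \otimes H^1(\Pi, \bF_p(d)).
\]
By Lemma~\ref{choice of elements}, every linear functional on $M_d/p$ extends to $H^1(\Pi, \bF_p(d))$.
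Extend the functional that defines~$e_{ij}$, and apply it to~$\varepsilon$. The result is a class on $Y^{h\Pi}$ that pulls back to the reduction of~$e_{ij}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main split} and Corollary~\ref{K-groups}]
Taking homotopy limits in Theorem~\ref{holonomy theorem} gives $BG(\cO)^\wedge_p \simeq (G_c^f)^\wedge_p$.
By Theorem~\ref{dimension}, the inclusion of an Iwahori subgroup induces an equivalence of $p$-profinite classifying spaces. This proves the theorem.

The homotopy groups of $BG(\cO/p^m)^\wedge_p$ are finite, so their limit is $\pi_*(BG(\cO)^\wedge_p)$.
If $G \neq 1$ is semisimple and simply connected, then $p \geq 5$ and the group $G(\cO/p^m)$ is perfect.
Its plus construction is simply connected, with finite homotopy groups, and their $p$-parts are the homotopy groups of $BG(\cO/p^m)^\wedge_p$. The corollary follows.
\end{proof}

\subsection{Morava stabilizer groups.}
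When $K = \bQ_p$, the extended Morava stabilizer group is $\bG_n = \cO_D^\times \rtimes \Gal(\bF_{p^n}/\bF_p) \cong D^\times/p^{\bZ}$.

\begin{proof}[Proof of Theorem~\ref{main division}]
The first statement is case~(B) of Theorem~\ref{holonomy theorem}.
The conjugation action of~$D^\times$ on $H^*(\cO_D^\times, \bQ_p)$ is trivial, by Section~\ref{Lazard isomorphism}.
By Theorem~\ref{integral cohomology}, the same is true with coefficients in $\bZ_p$ and~$\bF_p$.
Since $[\bG_n : \cO_D^\times] = n$ is prime to~$p$, it follows that $\widehat{B\cO_D^\times} \to \widehat{B\bG_n}$ is an equivalence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{chromatic}]
For a pro-space $X = \{X_\alpha\}$, consider the $E_\infty$-ring
\[
\cD(X) := \holim_m \left(\colim_\alpha\, (\tau_{\leq m}\bS)^{X_\alpha}\right)^\wedge_p.
\]
The spectrum $(\tau_{\leq m}\bS)/p$ is a finite extension of shifts of~$H\bF_p$, so $\cD$ inverts isomorphisms on $\bF_p$-cohomology.
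We have just proved that $\widehat{B\bG_n} \simeq \widehat{U(n)}$, and so
\[
\cD(\{B(\bG_n/U)\}_U) \simeq \cD(U(n)) = \bS_p^{U(n)}.
\]
Totalizations commute with filtered colimits of uniformly truncated spectra. Hence the left-hand side is the totalization of the connective cosimplicial ring
\[
\cD(\bG_n^\bullet) = \Big(\colim_U \prod\nolimits_{(\bG_n/U)^\bullet}\bS\Big)^\wedge_p,
\]
whose $\pi_0$ is the complex of continuous cochains $C(\bG_n^\bullet, \bZ_p)$.

The descent spectral sequence is that of $A^\bullet := L_{K(n)}E^{\wedge(\bullet+1)}$, which has totalization $L_{K(n)}\bS$ and homotopy groups $C(\bG_n^\bullet, E_*)$.
By~\cite{DH} and~\cite[Theorem~5.4.4]{Rognes}, the rings $E^{hU}$ form a compatible system of $\bG_n/U$-Galois extensions of $L_{K(n)}\bS$, mapping to~$E$.
The Amitsur complex of $E^{hU}$ is thus $\prod_{(\bG_n/U)^\bullet}E^{hU}$, and it receives the unit map from $\prod_{(\bG_n/U)^\bullet}\bS$.
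Passing to the colimit and completing, we obtain a map $\cD(\bG_n^\bullet) \to A^\bullet$, which on~$\pi_0$ is induced by $\bZ_p \subset E_0$.
Its totalization is the required map $\bS_p^{U(n)} \to L_{K(n)}\bS$.

Since $\cD(\bG_n^\bullet)$ is connective, every element of $\pi_{-s}\bS_p^{U(n)}$ has filtration at least~$s$, and its image in $H^s(\bG_n, \bZ_p)$ is a permanent cycle.
The projections of $U(n)^\wedge_p \simeq \prod_i (S^{2i-1})^\wedge_p$ to its factors give elements $\zeta_i \in \pi_{1-2i}\bS_p^{U(n)}$,
and the exterior algebra that they generate maps isomorphically onto $H^*(\bG_n, \bZ_p)$.
By naturality, the image of $H^*(\bG_n, \bZ_p)$ in $H^*(\bG_n, E_0)$ consists of permanent cycles.

Finally, $H^*(\bG_n, \bZ_p) = H^*(\bG_n, W(\bF_{p^n}))$, because $\Gal(\bF_{p^n}/\bF_p)$ acts trivially on $H^*(\cO_D^\times, \bZ_p)$.
This torsion-free group injects into $H^*(\bG_n, E_0)$, by~\cite[Theorem~B]{BSSW}.
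The groups $H^*(\bG_n, E_u)$ with $u \ne 0$ are torsion, as one sees from the action of the centre of~$\bG_n$.
So no nonzero class of $H^*(\bG_n, \bZ_p)$ becomes a boundary, and $\wedge_{\bZ_p}(\zeta_1, \ldots, \zeta_n) \to \pi_*L_{K(n)}\bS$ is injective.
\end{proof}

\end{document}
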